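\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\veps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\dom}{dom}

\title{Re-Weighted Least-Squares for Exact Penalty Subproblems\\
Below the Cube-Root Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present a randomized re-weighting algorithm that solves exact penalty
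subproblems with $m$ rows, over arbitrary products of closed convex sets, to
relative accuracy $\veps\ge m^{-1/5}$ with $O(m^{1/3-c}\veps^{-2/3})$ diagonally
weighted least-squares solves in expectation. Here $c>0$ is an absolute
constant, and the bound does not depend on the conditioning of the data. The same
bound holds for $(1+\veps)$-approximate $\ell_1$ regression, $\ell_\infty$
regression and sums of Euclidean norms. For general matrices, the best known
exponent of $m$ has been $1/3$ since the introduction of width reduction in 2011.
The output is always correct. For any $\delta>0$, the work outside the solves can
be held to $O(m^{1+\delta})$ operations per solve, plus vector updates, at the
price of a smaller $c$.
\end{abstract}

\section{Introduction}

An exact penalty subproblem on a product set has the form
\begin{equation}\label{penalty}
 \min_{x\in\R^n}\ J_0(x):=g^Tx+\tfrac12x^THx+\sum_{i=1}^l
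 \mathrm{dist}_2(A_ix+b_i\mid C_i),
\end{equation}
where $H=A_0^TA_0$ and each $C_i\subset\R^{m_i}$ is non-empty, closed and convex.
Burke, Curtis, Wang and Wang \cite{BCWW} proposed two matrix-free methods for
\eqref{penalty}, an iterative re-weighting algorithm (IRWA) and an alternating
direction method. Each solves one weighted least-squares problem per iteration
and reaches accuracy $\veps$ in $O(1/\veps^2)$ iterations, with constants that
depend on the data. This paper asks how few such solves are needed when the
weights may be chosen freely.

The question has been studied closely for $\ell_1$ and $\ell_\infty$ regression
with $m$ rows. Interior point methods use about $\sqrt m$ solves. The width
reduction technique of Christiano, Kelner, M\c{a}dry, Spielman and Teng
\cite{CKMST} lowered this to $\tilde O(m^{1/3})$ at fixed accuracy, and Chin,
M\c{a}dry, Miller and Peng \cite{CMMP} extended it to sums of norms. Ene and
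Vladu \cite{EV} obtained $\tilde O(m^{1/3}\veps^{-2/3}+\veps^{-2})$ with a direct
re-weighting scheme. Acceleration with a ball oracle gives the same exponent
\cite{Ball}, and Lewis weights replace $m$ by the rank \cite{JLS,ENV,MP}. To our
knowledge, no exponent below $1/3$ has been published for general matrices. We
show that $1/3$ is not the limit.

It is convenient to work with the problem
\begin{equation}\label{P}
 \min_{x\in\R^n}\ J(x):=g^Tx+f(Ax),\qquad f(y):=\sum_{i=1}^l f_i(y_i),
\end{equation}
where $A\in\R^{m\times n}$ has row blocks $A_i\in\R^{m_i\times n}$ and each $f_i$
is convex and $1$-Lipschitz in the Euclidean norm. A \emph{solve} takes scalars
$\omega_i>0$ and vectors $p_i$, and returns a minimizer $x$ of
\begin{equation}\label{solve}
 g^Tx+\tfrac12\sum_{i=1}^l\omega_i\norm{A_ix-p_i}^2
\end{equation}
together with $Ax$. This is one linear system in $A^T\Omega A$ with $\Omega$
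diagonal, and it has the form of the IRWA subproblem. Our algorithm has no other
access to $A$.

\begin{theorem}\label{main}
Fix $\delta\in(0,1]$. Suppose that \eqref{P} has a minimizer $x^*$, and that we
are given $x^0$, $Ax^0$, a positive number $R_0\ge\sum_i\norm{A_i(x^*-x^0)}$, and
$\veps\in[m^{-1/5},1]$. Set
\[
 \cN:=m^{1/3-\delta/20000}\,\veps^{-2/3}.
\]
There is a randomized algorithm whose output $x$ always satisfies
$J(x)\le J(x^*)+\veps R_0$. In expectation it uses $O(\cN)$ solves, $O(\cN)$
evaluations of $f$ and a subgradient, and $O((n+m^{1+\delta})\cN)$ further
operations.
\end{theorem}

The consequences for \eqref{penalty} and for regression are derived in
\S\ref{sec.app}. The saving in the exponent is very small, and we have not tried
to optimize it.

The exponent $1/3$ arises from a balance. If the dual iterates have entries of
size at most $\rho$, then about $\rho$ re-weighting steps suffice. An entry above
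$\rho$ is suppressed, or \emph{clamped}, by an extra weight, which uses $\rho^2$
units of an energy budget of size $m$. Clamping one entry can push up another, so
up to $m/\rho^2$ solves may be spent discovering these entries one at a time. Our
algorithm predicts a set of entries whose clamping gains nearly as much energy as
any short chain of such discoveries. The prediction comes from a random sketch,
which costs solves of its own and so must be reused many times. We show that
about $t^{5/6}$ solves support $t$ predictions.

Three earlier ideas enter the proof. The energy argument of \S\ref{sec.alg} is a
form of width reduction \cite{CKMST,EV}. The reuse of the sketch rests on the fact
that about $\sqrt q$ samples can answer $q$ adaptive questions \cite{DFHPRR,BNSSSU},
which was brought to sketching in \cite{HKMMS}. Charging the corrections of a
matrix model to a Frobenius-norm potential is akin to the approach of \cite{KOS}
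for matrix games. Sketches were used in \cite{GLP,BGJ,AJK}, and privacy arguments
in \cite{BGJ}, to lower the cost of an iteration. Here they lower the number of
solves. The main new ingredient is the operator $T$ of \S\ref{sec.pred}.

\subsection{Notation}

The symbol $\norm{\cdot}$ denotes the Euclidean or spectral norm, and
$\norm{z}_M^2:=z^TMz$. The $i$th block of $z\in\R^m$ is $z_i$, while $e_j$ is the
$j$th of the $m$ coordinate vectors. For a set $S$ of blocks, $I_S$ is the
coordinate projection onto those blocks. We write $f^*$ for the convex conjugate,
$J^*:=J(x^*)$ and $L:=\log_2m$. Arithmetic is exact, random sampling has unit
cost, and a singular value decomposition has its usual cubic cost. Constants may
depend on $\delta$.

Appending zero rows with $f_i=0$ increases $m$ without changing the problem. We
therefore assume that $m$ exceeds a threshold depending only on $\delta$. For the
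same reason, the restriction $\veps\ge m^{-1/5}$ may be relaxed by any constant
factor.

\section{A Look-Ahead Re-weighting Algorithm}\label{sec.alg}

Let $D:=\lfloor m^{\delta/2000}\rfloor$, so that $D$ exceeds any fixed power of $L$.
Let $\rho$ be the largest power of two not exceeding $(m\veps)^{1/3}D^{-4/9}$, and set
\[
 t:=D^{384},\qquad R:=m/\rho^2,\qquad K:=R/D,\qquad N:=\lceil 41L\rho/\veps\rceil .
\]
Direct substitution gives
\begin{equation}\label{params}
 K=\Theta(m^{1/3}\veps^{-2/3}D^{-1/9}),\quad t\le K=O(m^{7/15}),\quad
 ND^{1/3}=O(LK),\quad N\le K\le\rho^2 .
\end{equation}
Call block $i$ \emph{small} if $m_i\le D$, and put $\sigma_i:=\min\{m_i,t\}^{1/2}$.
Then $\sum_i\sigma_i^2\le m$.

We normalize the problem in three ways. Translate it so that $x^0=0$. Replace
$A_i$ by $A_i/\sigma_i$ and $f_i$ by $f_i(\sigma_i\,\cdot)$. Finally, replace $J$
by $\theta J(\cdot/\theta)$ with $\theta=R/R_0$. Now $f_i$ is $\sigma_i$-Lipschitz,
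and with $y^*:=Ax^*$ we have
\begin{equation}\label{normal}
 \sum_i\sigma_i\norm{y_i^*}\le R,\qquad
 \norm{u_i}\le\sigma_i\quad\text{for all }u\in\dom f^* .
\end{equation}
The dual iterates lie in $\cV:=\{v\mid A^Tv=-g\}$. By optimality of $x^*$, there
is a point $v^*\in\cV\cap\partial f(y^*)$. If $M$ is a positive multiple of the
identity on each block, then the $M$-projection of $p$ onto $\cV$ costs one solve.
Indeed, it equals $p+M^{-1}Ax$, where $x$ minimizes
$g^Tx+\frac12\norm{Ax+Mp}_{M^{-1}}^2$.

The algorithm tests a target value $\tau$. It maintains $v\in\cV$, an estimate $y$
of $y^*$, and weights $W:=\mathrm{diag}(w_1I_{m_1},\dots,w_lI_{m_l})$. Let
\[
 \cC:=\{z\in\cV\mid\ip yz\le\beta\},\qquad\beta:=f(y)-\tau .
\]
The \emph{energy} of a set $S$ of blocks is
\[
 E(S):=\min_{z\in\cC}\ \norm{z-v}^2+\norm z_W^2+D\norm{I_Sz}^2 .
\]
It is non-decreasing in $S$. We denote the minimizer by $z(S)$.

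\begin{lemma}\label{lem.solve}
If $\cC=\emptyset$, then two solves detect this and give a point $x$ with
$J(x)<\tau$. Otherwise, two solves give $z=z(S)$ and multipliers $x=x(S)$ and
$\lambda=\lambda(S)\ge0$ with
\begin{equation}\label{kkt}
 z-v+(W+DI_S)z-Ax+\lambda y=0,\qquad\lambda(\ip yz-\beta)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $M:=I+W+DI_S$, and let $z_\lambda$ be the $M$-projection of
$M^{-1}(v-\lambda y)$ onto $\cV$. Then $Mz_\lambda=v-\lambda y+Ax_\lambda$, where
$(z_\lambda,x_\lambda)$ can be taken affine in $\lambda$, and
$\ip y{z_\lambda}=\ip y{z_0}-\lambda\norm{z_1-z_0}_M^2$. A suitable $\lambda\ge0$
therefore exists unless $\ip y{z_0}>\beta$ and $z_1=z_0$. In that case $y=Ax$ for
$x:=x_1-x_0$. Hence $\ip yz=-g^Tx>\beta$ throughout $\cV$, so $\cC=\emptyset$ and
$J(x)<\tau$.
\end{proof}

The algorithm below calls a \emph{predictor}, which is constructed in
\S\ref{sec.pred}. In this section we only use that it returns fewer than
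$2D^{420}$ blocks.

\medskip
\noindent\underline{\bf Look-Ahead Iterative Re-Weighting Algorithm (LIRWA)}
\begin{description}
\item[Step 0:] (Initialization) Let $v$ be the point of least norm in $\cV$. Set
$y:=0$, $w_i:=\rho^{-2}$ for all $i$, $(X,\Lambda,\cE):=0$ and $k:=0$.

\item[Step 1:] (Look ahead) If $\cC=\emptyset$, return the point given by
Lemma~\ref{lem.solve}. Otherwise, let $U$ consist of the blocks returned by the
predictor and a block maximizing $\norm{v_i}$. If $E(U)\ge D\rho^2/2$, take the
\emph{long step} $(z,x,\lambda,e):=(z(U),x(U),\lambda(U),E(U))$ and go to Step 3.

\item[Step 2:] (Clamp greedily) Let $h:=\lceil2D^{1/3}\rceil$, $S_1:=\emptyset$ and
\[
 S_{r+1}:=S_r\cup\{i\text{ small}\mid\norm{z_i(S_r)}>2\rho\},\qquad r=1,\dots,2h .
\]
If $E(S_{2h+1})>3D\rho^2$, \emph{reset} the predictor and go to Step 1. Otherwise,
choose the $h$ indices $r$ with the smallest increments $E(S_{r+1})-E(S_r)$. Take
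the \emph{short step} in which $(z,x,\lambda)$ is the average of
$(z(S_r),x(S_r),\lambda(S_r))$ over these indices and $e:=\norm z_W^2$.

\item[Step 3:] (Accept the step) Set $v:=z$ and add $(x,\lambda,e)$ to
$(X,\Lambda,\cE)$. If $\cE>5m$, return $X/\Lambda$. If the step was long, go to Step 1.

\item[Step 4:] (Re-weight) Choose $\xi\in\partial f(y)$ and set
$y:=y+W(v-\xi)/(4\rho)$. Double every $w_i$ for which $\norm{y_i}>\sigma_iw_i$, and
set $k:=k+1$. If $k=N$ or $Z:=\sum_i\sigma_i^2w_i>60LR$, stop without returning a
point. Otherwise go to Step 1.
\end{description}

\begin{rem}\label{rem.steps}
A long step adds at least $D\rho^2/2=m/(2K)$ to $\cE$, and there are at most
$N\le K$ short steps. Hence a run accepts at most $12K$ steps. We have $Z\le60LR$
whenever a step is computed, and $Z\le120LR$ always.
\end{rem}

\subsection{Properties of the steps}

We repeatedly use the elementary inequality
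\begin{equation}\label{half}
 \norm{a'-a}^2+D\norm{a'}^2\ge\tfrac12\norm a^2 .
\end{equation}

\begin{defn}
A set is \emph{admissible} if it consists of at most $2D$ small blocks. A set $U$ is
\emph{valid} if either $E(U)\ge D\rho^2/2$, or $E(S)\le3D\rho^2$ for every
admissible $S$.
\end{defn}

Every superset of a valid set is valid.

\begin{lemma}\label{lem.greedy}
If the predictor returns a valid set, then Step 2 does not reset it. Whether or not
the set is valid, a short step satisfies $\norm{z_i}\le3\sigma_i\rho$ for all $i$,
and the sets $S_r$ used in it are admissible.
\end{lemma}

\begin{proof}
At $z'\in\cC$, the objective defining $E(S)$ is at least $E(S)+\norm{z'-z(S)}^2$.
Thus \eqref{half} gives
\begin{equation}\label{gain}
 E(S')\ge E(S)+\tfrac12\sum_{i\in S'\setminus S}\norm{z_i(S)}^2
 \qquad\text{for }S\subset S' .
\end{equation}
By induction, $E(S')\ge2\rho^2|S'|$ whenever $S_r\subset S'\subset S_{r+1}$. Suppose
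that Step 2 resets the predictor. Either $S_{2h+1}$ is admissible, or one of these
intermediate sets has exactly $2D$ blocks and energy at least $4D\rho^2$. In both
cases an admissible set has energy above $3D\rho^2$. Since $E(U)<D\rho^2/2$, the set
$U$ is not valid.

Now suppose that $E(S_{2h+1})\le3D\rho^2$. Then every $S_r$ has at most $3D/2$
blocks, and $\norm{z_i(S_r)}^2\le3\rho^2$ for $i\in S_r$. So a small block has
$\norm{z_i(S_r)}>2\rho$ for at most one $r$. Each chosen increment is at most
$3D\rho^2/h$, so if that $r$ is chosen then $\norm{z_i(S_r)}^2\le6D\rho^2/h$ by
\eqref{gain}. The average therefore satisfies
$\norm{z_i}\le2\rho+\rho\sqrt{6D/h^3}\le3\rho$.

It remains to treat the blocks that are not small. Since $U$ contains the largest
block of $v$ and $E(U)<D\rho^2/2$, inequality \eqref{half} gives
$\norm{v_i}^2\le D\rho^2$ for all $i$. Also $\norm{z(S_r)-v}^2\le3D\rho^2$. Hence
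$\norm{z_i}\le3\sqrt D\rho\le3\sigma_i\rho$.
\end{proof}

\begin{lemma}\label{lem.step}
Every step $(z,x,\lambda,e)$ taken from $v$ satisfies, for all $u\in\dom f^*$,
\[
 2\big[g^Tx+\ip{Ax}u-\lambda(f^*(u)+\tau)\big]
 \le\norm{v-u}^2-\norm{z-u}^2-e+60LR+2D^{805}.
\]
\end{lemma}

\begin{proof}
Let $S$ be $U$ or one of the $S_r$, and write $W':=W+DI_S$. Take the inner product
of \eqref{kkt} with $2(z-u)$, and use
\begin{align*}
 2\ip{z-v}{z-u}&=\norm{z-v}^2+\norm{z-u}^2-\norm{v-u}^2,\\
 2\ip{W'z}{z-u}&\ge\norm z_{W'}^2-\norm u_{W'}^2,\\
 -\ip{Ax}{z-u}&=g^Tx+\ip{Ax}u,\\
 \lambda\ip y{z-u}&=\lambda(f(y)-\tau-\ip yu)\ge-\lambda(f^*(u)+\tau).
\end{align*}
By \eqref{normal}, $\norm u_{W'}^2\le Z+Dt|S|\le60LR+2D^{805}$. This proves the claim
for $(z(S),x(S),\lambda(S),E(S))$, and so for long steps. For a short step, average
these inequalities and use the convexity of $\norm{\cdot-u}^2$ and
$\norm\cdot_W^2$, together with $E(S_r)\ge\norm{z(S_r)}_W^2$.
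\end{proof}

\subsection{Convergence of LIRWA}

The next result holds however badly the predictor performs.

\begin{theorem}\label{thm.cvg}
\begin{enumerate}
\item[(a)] Any point $x$ returned by LIRWA satisfies $J(x)<\tau$.
\item[(b)] Suppose that $\tau\ge J^*$ and LIRWA stops in Step 4. Then $k=N$ and
$\tau<J^*+\veps R$. Moreover, the average $\bar v\in\cV$ of the points reached by the
$N$ short steps satisfies $\norm{\bar v_i}\le(1+\veps)\sigma_i$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Lemma~\ref{lem.solve}, we need only consider a return in Step 3. Sum the
inequality of Lemma~\ref{lem.step} over all steps. By Remark~\ref{rem.steps} and
\eqref{params}, the constant terms contribute at most
\[
 12K(60LDK+2D^{805})=O(LDm^{14/15}+m^{7/15+805/2000}),
\]
which is less than $m$. The initial point $v^0$ satisfies
$\norm{v^0}\le\norm{v^*}\le\sqrt m$, so $\norm{v^0-u}^2\le4m$. Since $\cE>5m$, we obtain
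\[
 g^TX+\ip{AX}u<\Lambda(f^*(u)+\tau)\qquad\text{for all }u\in\dom f^* .
\]
The left side vanishes at $u=v^*$, so $\Lambda>0$. Taking
$u\in\partial f(AX/\Lambda)$ gives $J(X/\Lambda)<\tau$.

(b) Consider the state after $k$ executions of Step 4, and let $\sum'$ denote a sum
over these executions. In each of them $a:=v-\xi$ satisfies
$\norm{a_i}\le4\sigma_i\rho$ by Lemma~\ref{lem.greedy}. Thus $y_i$ moves by at most
$\sigma_iw_i$, and the doubling rule maintains $\norm{y_i}\le\sigma_iw_i$. Over the
executions that use a given value of $w_i$, the net displacement of $y_i$ is at most
$3\sigma_iw_i$, so the sum of the corresponding $a_i$ has norm at most
$12\rho\sigma_i$. Since $1\le\rho^2w_i\le120Lm\le m^2$, each $w_i$ takes at most $3L$
values. Therefore,
\begin{equation}\label{balance}
 \norm{\textstyle\sum'a_i}\le36L\rho\sigma_i .
\end{equation}

Define $\Psi:=\sum_i(\norm{y_i}^2/w_i+\sigma_i^2w_i/2)$. Initially $\Psi\le R/2$, and
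always $\Psi\ge Z/2$. A doubling does not increase $\Psi$, because it occurs only when
$\norm{y_i}>\sigma_iw_i$. The update of $y$ changes $\Psi$ by
$\ip ya/(2\rho)+\norm a_W^2/(16\rho^2)$. For the second term, $\cE\le5m$ and
$k\le\rho^2$ give
\[
 \frac1{16\rho^2}{\sum}'\norm a_W^2\le\frac{2\cE+2kZ}{16\rho^2}\le R+\frac Z8 .
\]
For the first term, we use $v\in\cC$, the subgradient inequality, and
$\ip v{y^*}=-g^Tx^*$ to obtain
\[
 \ip ya\le f(y)-\ip\xi y-\tau\le f(y^*)-\ip\xi{y^*}-\tau=J^*-\tau+\ip a{y^*}.
\]
By \eqref{normal} and \eqref{balance}, $\sum'\ip a{y^*}\le36L\rho R$. Combining these
bounds yields
\[
 \frac38Z+\frac{k(\tau-J^*)}{2\rho}\le\frac R2+R+18LR\le20LR .
\]
Hence $Z<60LR$, so the algorithm stops in Step 4 only when $k=N$. Then
$\tau-J^*\le40L\rho R/N<\veps R$. Dividing \eqref{balance} by $N$ and using
$\norm{\xi_i}\le\sigma_i$ gives the bound on $\bar v$.
\end{proof}

\section{The Predictor}\label{sec.pred}

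We now construct a predictor that returns valid sets at an amortized cost of $O(1)$
solves. It maintains a matrix $T$ whose range is supported on few coordinates. The
aim is that, for every admissible $S$, applying $T$ to the dual multiplier of $S$
leaves the dual objective almost as large.

The calls are grouped into \emph{epochs}. Let $M:=\max\{W,I\}$ entrywise. The
diagonal entries of $M$ are powers of two, are at least $1$, and never decrease. Let
$M_0$ be the value of $M$ at the start of the epoch, and put
\[
 \Delta:=M-M_0,\qquad\cA:=\{j\mid\Delta_{jj}>0\}.
\]
Define the matrix $Q$ by letting $Qa$ minimize $\norm z_{M_0}^2-2\ip az$ over
$\ker A^T$. The minimum value is $-\norm a_Q^2$, and $Q$ is symmetric with
$0\preceq Q\preceq M_0^{-1}\preceq I$. We never form $Q$. A product $Qa$ costs two
solves, being the difference of the $M_0$-projections of $M_0^{-1}a$ and $0$ onto $\cV$.

At each call, let $p:=(I+W)^{-1}v$ and let $c$ be the $M_0$-projection of $p$ onto
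$\cV$. Let $U_0$ consist of the $D^{420}$ blocks on which $\norm{c_i}$ is largest (all
blocks, if there are fewer), and put $\hat c:=I_{U_0}c$. When
$\norm{\hat c}^2\le D\rho^2$, let $B$ be the matrix with the following rows:
\begin{enumerate}
\item[(i)] $(Qe_j)^T$ for $j\in\cA$;
\item[(ii)] $(Qu)^T$ for $u$ in a $Q$-orthonormal family, which is extended during
the epoch by the Gram--Schmidt process so that, modulo $\ker Q$, its span contains the
current $y$ and every $e_j$ with $\Delta_{jj}>D^2$;
\item[(iii)] the single row $\hat c^T/(\rho\sqrt D)$.
\end{enumerate}
Each of the three groups has spectral norm at most $1$, so $\norm B^2\le3$. The rows in
(ii) and (iii) are computed and form a known matrix $B_0$. The rows in (i) are too
numerous to compute.

For $T\in\R^{m\times m}$, let $d_j:=(I-T)e_j$ and $G:=Q+I/D$, and define
\[
 \Phi:=\sum_{j=1}^m\big(\norm{Te_j}_G^2+D^3\norm{Bd_j}^2\big),\qquad
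 \Gamma_{jj'}:=\ip{Te_j}{Gd_{j'}}-D^3\ip{Bd_j}{Bd_{j'}} .
\]
The predictor reduces $\Phi$ until all entries of $\Gamma$ are small. To do so it makes
\emph{selections}, by a rule given in \S\ref{sec.select}. A selection is either the word
``stop'' or a triple $(j,j',\pm)$. We call it \emph{accurate} if
\[
 \max_{j,j'}|\Gamma_{jj'}|\le3D^{-4}\ \text{ in the first case},\qquad
 \pm\Gamma_{jj'}\ge D^{-4}\ \text{ in the second}.
\]
An epoch may make at most $q:=tD^{23}=D^{407}$ selections.

\medskip
\noindent\underline{\bf Predictor}
\begin{description}
\item[Step P0:] (Open an epoch) If this is the first call, or a reset has just
occurred, or the epoch has served $t$ calls, or $|\cA|>t$, then open a new epoch. Set
$M_0:=M$, $T:=0$ and $\cT:=\emptyset$, discard the rows of $B$, and draw a new sample
for the selection rule.

\item[Step P1:] (Update the rows) Compute $c$. If $\norm{\hat c}^2>D\rho^2$, go to
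Step P4. Otherwise update $B$.

\item[Step P2:] (Select) If the epoch has made $q$ selections, go to Step P4.
Otherwise make a selection, and go to Step P4 if it is ``stop''.

\item[Step P3:] (Update $T$) For the selection $(j,j',\pm)$, set
$T:=T\mp\frac1{30}D^{-11}d_{j'}e_j^T$ and add $j,j'$ to $\cT$. Delete from the singular
value decomposition of $T$ all terms whose singular value exceeds $2D^2$. Go to Step P2.

\item[Step P4:] (Output) Return $U_0$ together with all blocks that meet $\cT$.
\end{description}

By induction, $T$ vanishes outside $\cT\times\cT$. We also have $|\cT|\le2q$ and
$\norm{I-T}\le3D^2$. In particular, fewer than $2D^{420}$ blocks are returned.

\subsection{Validity of the predictions}

\begin{lemma}\label{lem.valid}
If Step P4 is reached from Step P1, or after an accurate ``stop'', then the set $U$
that it returns is valid.
\end{lemma}

\begin{proof}
Dividing $z,v,p,c,\beta$ and $\cV$ by $\rho$, we may assume that $\rho=1$. Define
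\[
 \tilde E(S):=\min_{z\in\cC}\ \norm{z-c}_{M_0}^2+\norm{z-p}_\Delta^2+D\norm{I_Sz}^2 .
\]
There are constants $\kappa_0,\kappa_1\ge0$ such that, for all $z\in\cV$,
\[
 \norm{z-v}^2+\norm z_W^2=\kappa_0+\norm{z-p}_{I+W}^2,\qquad
 \norm{z-p}_M^2=\kappa_1+\norm{z-c}_{M_0}^2+\norm{z-p}_\Delta^2 .
\]
Put $\kappa:=\kappa_0+\kappa_1$. Since $M\preceq I+W\preceq2M$, every $S$ satisfies
\begin{equation}\label{compare}
 \kappa+\tilde E(S)\le E(S)\le2\kappa+2\tilde E(S).
\end{equation}
If $\norm{\hat c}^2>D$, then $\tilde E(U)>D/2$ by \eqref{half}, and $U$ is valid.
Otherwise we shall show that, for admissible $S$,
\begin{equation}\label{claim}
 \tilde E(S)\ge D\quad\Longrightarrow\quad\tilde E(U)\ge D-20 .
\end{equation}
This suffices. If $E(U)<D/2$, then \eqref{compare} and \eqref{claim} give $\kappa<D/2$
and $\tilde E(S)<D$, and hence $E(S)<3D$.

By duality for convex quadratic programs, $\tilde E(S)$ is the maximum of $2\ell-\chi$,
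where
\begin{align*}
 \ell&:=\ip\phi c+\ip\psi{c-p}+\lambda(\ip yc-\beta),\\
 \chi&:=\norm{\phi+\psi+\lambda y}_Q^2+\norm\phi^2/D+\sum_{j\in\cA}\ip\psi{e_j}^2/\Delta_{jj}.
\end{align*}
The maximum is taken over $\phi$ supported on $S$, $\psi$ supported on $\cA$, and
$\lambda\ge0$. These points form a cone, so $\ell=\chi=\tilde E(S)$ at a maximizer. If
$\tilde E(S)\ge D$, we can therefore scale a maximizer down to a point with $\chi=D$ and
$2\ell-\chi\ge D$. We show that replacing $\phi$ by $T\phi$, which is supported on $U$,
lowers $2\ell-\chi$ by at most $20$.

From $\chi=D$ we get $\norm\phi\le D$. As $\phi$ has at most $2D^2$ non-zero entries,
$\norm\phi_1^2\le2D^4$. Write $\psi=\psi'+\psi''$, where $\psi'$ is the part on the
coordinates with $\Delta_{jj}\le D^2$. Then $\norm{\psi'}^2\le D^3$, and so
\[
 \norm{\psi''+\lambda y}_Q\le\sqrt D+\norm\phi+\norm{\psi'}\le3D^{3/2}.
\]
Expand $Q\psi'$ in the rows (i), $Q(\psi''+\lambda y)$ in the rows (ii), and $\hat c$ in
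the row (iii). This gives a vector $a$ with
\[
 Q(\psi+\lambda y)-\hat c=B^Ta,\qquad\norm a^2\le D^3+9D^3+D\le11D^3 .
\]
Let $d:=\phi-T\phi$. By bilinearity, $\phi^T\Gamma\phi=\ip{T\phi}{Gd}-D^3\norm{Bd}^2$.
The change in $2\ell-\chi$ is therefore
\begin{align*}
 &2\ip{Q(\psi+\lambda y)-c}d+\norm\phi_G^2-\norm{T\phi}_G^2\\
 &\qquad=2\ip a{Bd}-2\ip{c-\hat c}d+\norm d_G^2+2\ip{T\phi}{Gd}\\
 &\qquad\ge\big(2\ip a{Bd}+2D^3\norm{Bd}^2\big)+2\phi^T\Gamma\phi-2\ip{c-\hat c}d .
\end{align*}
The term in parentheses is at least $-\norm a^2/(2D^3)\ge-6$. Since the ``stop'' was
accurate, $2\phi^T\Gamma\phi\ge-6D^{-4}\norm\phi_1^2\ge-12$. Finally, every block of
$c-\hat c$ has squared norm at most $D^{-419}$, while $d$ is supported on at most
$2D+2q\le3D^{407}$ blocks and $\norm d\le3D^3$. Thus
$|\ip{c-\hat c}d|\le3\sqrt3D^{-3}\le1$. This proves \eqref{claim}.
\end{proof}

\begin{lemma}\label{lem.count}
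If all selections of an epoch are accurate, then fewer than $q$ are made, and every set
returned during the epoch is valid.
\end{lemma}

\begin{proof}
The potential $\Phi$ is non-negative, and it is zero when the epoch opens. Removing a row
of $B$ does not increase it. Adding a row $b^T$, which has norm at most $1$, increases it
by $D^3\norm{(I-T)^Tb}^2\le9D^7$. An epoch adds at most $t$ rows of type (i), $2t$ of type
(ii) and $t$ of type (iii). The total increase is thus at most $36tD^7$.

Put $\gamma:=D^{-11}/30$. The rank-one update in Step P3 alters only column $j$ of $T$,
and it changes $\Phi$ by
\[
 \mp2\gamma\Gamma_{jj'}+\gamma^2\big(\norm{d_{j'}}_G^2+D^3\norm{Bd_{j'}}^2\big)
 \le-2\gamma D^{-4}+30\gamma^2D^7=-D^{-15}/30 .
\]
To see that the deletions do not increase $\Phi$, note that $\Phi$ is a trace. It equals
the sum of $\norm{Tu}_G^2+D^3\norm{B(u-Tu)}^2$ over any orthonormal basis, and we use the
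right singular vectors $u$ of $T$. A deletion affects one term of this sum. Before it, the
term exceeds $(2D^2)^2/D=4D^3$. After it, the term equals $D^3\norm{Bu}^2\le3D^3$.

Consequently there are at most $1080tD^{22}$ updates and at most $t$ stops, which is fewer
than $q$ in all. The last assertion follows from Lemma~\ref{lem.valid}.
\end{proof}

\subsection{The selection rule}\label{sec.select}

We estimate the entries of $\Gamma$ from random products with $Q$. The columns of $T$
depend on earlier estimates, and they may have more non-zero entries than the number of
products we can afford, so a union bound is not available. We use instead the exponential
mechanism of \cite{MT}. The following lemma is a form of the results of
\cite{DFHPRR,BNSSSU}, and its proof is the monitor argument of \cite{BNSSSU}. We include it
for completeness.

\begin{lemma}\label{lem.adaptive}
Let $\omega^1,\dots,\omega^\nu$ be independent copies of a random element $\omega$. In each
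of at most $q$ rounds, a list of at most $P$ functions with values in $[-1,1]$ is presented.
The list is determined by the earlier choices, and a function $F$ on it is chosen with
probability proportional to $\exp(\theta\sum_rF(\omega^r))$. Let $\alpha>0$,
$\theta=\alpha/(16\sqrt q)$ and $\nu\ge64\sqrt q\,(1+\ln(qP))/\alpha^2$. Then, with
probability at least $1/2$, the mean $\bE F(\omega)$ of every chosen function is within
$\alpha$ of the largest mean on its list.
\end{lemma}

\begin{proof}
Take a round with the largest shortfall in the mean, and let $Y\ge0$ be that shortfall. Let
$\bar F$ be a function of largest mean in that round minus the chosen function. Then $\bar F$
is determined by the sequence of choices, takes values in $[-2,2]$, and has mean $Y$. By the
form of the selection probabilities and a union bound,
$\Pr[\sum_r\bar F(\omega^r)\ge x]\le qPe^{-\theta x}$. Hence
\[
 \bE\sum_r\bar F(\omega^r)\le(1+\ln(qP))/\theta .
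\]
Now fix the sample and alter one $\omega^r$. Every exponent changes by at most $2\theta$.
By Hoeffding's lemma, the Kullback--Leibler divergence between the two laws of a single choice
is at most $(4\theta)^2/8=2\theta^2$. By the chain rule and Pinsker's inequality, the two laws
of the whole sequence are within total variation distance $\theta\sqrt q$. Replacing
$\omega^r$ in the selection rule by an independent copy makes $\bar F$ independent of
$\omega^r$ and preserves the law of $Y$. Therefore
$\bE Y\le\bE\bar F(\omega^r)+4\theta\sqrt q$. Averaging over $r$ gives $\bE Y\le\alpha/2$,
and Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem.sample}
There is a selection rule such that, given the history before an epoch, all selections of the
epoch are accurate with probability at least $1/2$. It uses $O(t/D^2)$ solves and
$O(m^{1+\delta})$ other operations per epoch.
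\end{lemma}

\begin{proof}
Let $s:=t^{1/3}=D^{128}$. We maintain a partition $\cA=\cA'\cup\cA''$. New coordinates enter
$\cA''$, and $\cA''$ is merged into $\cA'$ whenever $|\cA''|>s^2$. Since $|\cA|\le t$, there are
at most $s$ merges in an epoch.

Let $\omega=(\zeta,\eta^1,\dots,\eta^s,\tilde\eta^1,\dots,\tilde\eta^s)$ consist of independent
uniformly random vectors in $\{-1,1\}^m$. Let $\zeta'$ agree with $\zeta$ on $\cA'$ and vanish
elsewhere. For each copy of $\omega$ we compute $Q\zeta$, $Q\eta^r$ and $Q\tilde\eta^r$ once,
and $Q\zeta'$ after each merge. This costs $O(s)$ solves per copy. For a pair $(j,j')$, let
$\mu$ and $\tilde\mu$ be the restrictions to $\cA''$ of
\[
 \frac1s\sum_{r=1}^s\ip{Q\eta^r}{d_j}\,\eta^r\qquad\text{and}\qquad
 \frac1s\sum_{r=1}^s\ip{Q\tilde\eta^r}{d_{j'}}\,\tilde\eta^r ,
\]
and define
\begin{align*}
 Y_{jj'}(\omega):={}&\ip\zeta{Te_j}\ip{Q\zeta}{d_{j'}}+\ip{Te_j}{d_{j'}}/D\\
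 &-D^3\big[\ip{Q\zeta'}{d_j}\ip{Q\zeta'}{d_{j'}}+\ip\mu{\tilde\mu}
 +\ip{B_0d_j}{B_0d_{j'}}\big].
\end{align*}
The first term has mean $\ip{Te_j}{Qd_{j'}}$. The first two terms in brackets have as their
means the contributions to $\ip{Bd_j}{Bd_{j'}}$ of the rows indexed by $\cA'$ and $\cA''$,
respectively. Thus $\bE Y_{jj'}=\Gamma_{jj'}$.

A random sign vector satisfies $\bE\ip\zeta a^2\ip\zeta b^2\le3\norm a^2\norm b^2$. This bounds
the second moments of the terms involving $\zeta$. It also gives
\[
 \bE\mu\mu^T\preceq(\bE\mu)(\bE\mu)^T+(3\norm{d_j}^2/s)\,I,\qquad\norm{\bE\mu}\le\norm{d_j},
\]
and likewise for $\tilde\mu$. By independence,
\[
 \bE\ip\mu{\tilde\mu}^2=\mathrm{tr}\big(\bE\mu\mu^T\,\bE\tilde\mu\tilde\mu^T\big)
 \le\Big(1+\frac6s+\frac{9|\cA''|}{s^2}\Big)\norm{d_j}^2\norm{d_{j'}}^2
 \le16\norm{d_j}^2\norm{d_{j'}}^2 .
\]
Since $\norm{d_j},\norm{Te_j}\le3D^2$ and $\norm{B_0}^2\le2$, it follows that
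$\bE Y_{jj'}^2\le(100D^7)^2\le D^{15}$. Let $\bar Y_{jj'}$ be $Y_{jj'}$ clipped to
$[-D^{20},D^{20}]$. Then $|\bE\bar Y_{jj'}-\Gamma_{jj'}|\le D^{15}/D^{20}=D^{-5}$.

If $j,j'\notin\cT$, then $\Gamma_{jj'}=-D^3\ip{Be_j}{Be_{j'}}$, so
$|\Gamma_{jj'}|\le\max\{|\Gamma_{jj}|,|\Gamma_{j'j'}|\}$. Hence $\max|\Gamma_{jj'}|$ is attained
at a pair with $j\in\cT$, $j'\in\cT$ or $j=j'$. The list for a selection consists of the functions
$\pm D^{-20}\bar Y_{jj'}$ for these pairs, and of the constant $2D^{-24}$, which stands for
``stop''. Its length is at most $P:=11qm$. Given the history before the epoch, the run depends on
the sample only through the selections. So Lemma~\ref{lem.adaptive} applies with
$\alpha:=D^{-25}$ and $\nu:=t^{1/2}D^{62}$.

Suppose that the conclusion of that lemma holds. If ``stop'' is chosen, then
$\max|\Gamma_{jj'}|\le2D^{-4}+2D^{-5}\le3D^{-4}$. If $(j,j',\pm)$ is chosen, then
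$\pm\Gamma_{jj'}\ge2D^{-4}-2D^{-5}\ge D^{-4}$. All selections are therefore accurate.

The number of solves is $O(s\nu)=O(t^{5/6}D^{62})=O(t/D^2)$. The vectors $d_j$ and $Te_j$ have
$O(q)$ non-zero entries, so one value of $Y_{jj'}$ costs $O(tq)$ operations. The whole epoch
costs $O(q\cdot P\cdot\nu\cdot tq)=O(mD^{1859})=O(m^{1+\delta})$ operations.
\end{proof}

\section{Complexity of LIRWA}

\begin{theorem}\label{thm.cplx}
For any $\tau$, a run of LIRWA uses in expectation $O(LK)$ solves and
$O((n+m^{1+\delta})LK)$ other operations. This bound requires only that $\cV\ne\emptyset$.
\end{theorem}

\begin{proof}
Let $\bar Z:=\sum_i\sigma_i^2\max\{w_i,1\}$. By Remark~\ref{rem.steps}, $\bar Z$ increases by at
most $120LR=120LDK$ during the run. Consider an epoch that is not the last and does not end in a
reset. Either it contains $t$ accepted steps, or it ends with $|\cA|>t$. In the second case, the
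blocks on which $M$ has changed satisfy $\sum\min\{m_i,t\}\ge t$, so $\bar Z$ has increased by at
least $t$. There are thus at most $(12K+120LDK)/t\le D^2K/t$ such epochs.

Call an epoch \emph{good} if all its selections are accurate. By Lemmas~\ref{lem.greedy} and
\ref{lem.count}, a good epoch does not end in a reset, so there are at most $1+D^2K/t$ good epochs.
By Lemma~\ref{lem.sample}, each epoch that is opened is good with conditional probability at least
$1/2$. The expected number of epochs is therefore at most $2+2D^2K/t$.

We now count the solves.
\begin{enumerate}
\item The sample of an epoch costs $O(t/D^2)$ solves. The pass through Steps 1 and 2 that ends in
a reset, if there is one, costs $O(D^{1/3})$. The expected total is $O(t/D^2+K)=O(K)$.
\item Each accepted step needs $O(1)$ solves for $c$, $Qy$ and $E(U)$. The total is $O(K)$.
\item The short steps need $O(ND^{1/3})=O(LK)$ solves.
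\item The rows (ii) need one product $Qe_j$ for each coordinate with $\Delta_{jj}>D^2$ in an epoch.
Its block has $m_i\le|\cA|\le t$, so $\sigma_i^2=m_i$. Each such product thus accounts for an
increase of at least $D^2$ in $\bar Z$, and there are at most $120LK/D\le K$ of them.
\end{enumerate}
The selections, singular value decompositions and Gram--Schmidt steps cost $O(m^{1+\delta})$
operations per epoch. The remaining work is $O(n+mL)$ per solve.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
In the normalized problem, \eqref{normal} gives
\[
 J(0)-J^*=f(0)-f(y^*)+\ip{v^*}{y^*}\le2R .
\]
Start with $[\tau_-,\tau_+]:=[J(0)-2R,\,J(0)]$ and run LIRWA at the midpoint $\tau$. If it returns
a point, set $\tau_+:=\tau$. Otherwise set $\tau_-:=\tau$. By Theorem~\ref{thm.cvg}, we always hold a
point with $J(x)\le\tau_+$, and always $\tau_-\le J^*+\veps R$. After $O(L)$ runs we have
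$\tau_+-\tau_-\le\veps R$, and so $J(x)\le J^*+2\veps R$. Replacing $\veps$ by $\veps/2$ and undoing
the normalization gives the stated accuracy.

A run evaluates $f$ and a subgradient at most $N+1$ times. By Theorem~\ref{thm.cplx}, the expected
total number of solves is $O(L^2K)$. By \eqref{params}, $K=O(m^{1/3-\delta/18000}\veps^{-2/3})$.
Hence $K$ times any fixed power of $L$ is $O(\cN)$, which gives all three bounds.
\end{proof}

\section{Application to Exact Penalty Subproblems and Regression}\label{sec.app}

Throughout this section, $\delta$, $\veps$ and $\cN$ are as in Theorem~\ref{main}. We begin with
\eqref{penalty}. There we treat $A_0$ as one more block in \eqref{solve}, and we let $m$ be the total
number of rows of $A_0,\dots,A_l$.

\begin{cor}
Suppose that \eqref{penalty} has a minimizer $x^*$, and that a positive number
$R_0\ge\norm{x^*}_H^2+\sum_{i\ge1}\norm{A_ix^*}$ is given. Then a point $x$ with
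$J_0(x)\le J_0(x^*)+\veps R_0$ can be found with an expected number $O(\cN)$ of solves and of
projections onto each $C_i$.
\end{cor}

\begin{proof}
The function $f_i:=\mathrm{dist}_2(\cdot+b_i\mid C_i)$ is convex and $1$-Lipschitz, and one projection
gives its value and a subgradient. Let $r:=3\sqrt{R_0}$ and define the Huber function
\[
 h_r(z):=\min_{z'}\ \tfrac12\norm{z'}^2+r\norm{z-z'} .
\]
It equals $\frac12\norm z^2$ on the ball of radius $r$, and $\nabla h_r$ is the projection onto that
ball. Let $J$ be $J_0$ with $\frac12x^THx$ replaced by $h_r(A_0x)$. Then $J$ has the form \eqref{P},
with the extra block $rA_0$ and $f_0:=h_r(\cdot/r)$. As $\norm{A_0x^*}\le\sqrt{R_0}$, the convex
functions $J$ and $J_0$ agree near $x^*$, so $x^*$ minimizes $J$.

Apply Theorem~\ref{main} with $x^0=0$, radius $4R_0$ and accuracy $\veps/4$. Its output satisfies
$J(x)-J(x^*)\le\veps R_0$. On the other hand, the optimality of $x^*$ and the $1$-Lipschitz continuity
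of $\nabla h_r$ give
\[
 J(x)-J(x^*)\ge h_r(A_0x)-h_r(A_0x^*)-\ip{A_0x^*}{A_0(x-x^*)}
 \ge\tfrac12\norm{\nabla h_r(A_0x)-A_0x^*}^2 .
\]
If $\norm{A_0x}\ge r$, the right side would be at least $2R_0$. Hence $\norm{A_0x}<r$ and
$J_0(x)=J(x)$.
\end{proof}

For regression, no bound $R_0$ is needed and the error is multiplicative.

\begin{cor}
For each of the problems
\[
 \min_x\ \sum_{i=1}^l\norm{A_ix+b_i},\qquad\min_x\ \norm{Ax+b}_1,\qquad\min_x\ \norm{Ax+b}_\infty,
\]
a point whose value is within a factor $1+\veps$ of the optimum can be found with an expected number
$O(\cN)$ of solves.
\end{cor}

\begin{proof}
If the optimal value is zero, one least-squares solve finds a minimizer. Assume that it is positive.

The second problem is a special case of the first. For the first, the least-squares solution $x^0$
satisfies $J(x^0)\le\sqrt l\,J^*$, and the triangle inequality shows that $R_0=2J(x^0)$ may be used at
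any starting point. Theorem~\ref{main} with accuracy $1/8$ then yields a point of value at most
$J^*+J(x^0)/4$. After $O(L)$ repetitions the value is at most $2J^*$. One more application, with
accuracy $\veps/4$, gives the result.

For the third problem, let $\theta^*$ be the optimal value. Given a guess $\theta>0$, write the affine
set $\cV:=\{(Ax+b)/\theta\mid x\in\R^n\}$ as $\{v\mid\hat A^Tv=-\hat g\}$. Run LIRWA with $\tau=0$ on
$\hat J(x):=\hat g^Tx+\norm{\hat Ax}_1$, omitting the computation of the primal multipliers. The run
then needs only weighted projections onto $\cV$. These are solves with the matrix $A$, and each also
provides an $x$ representing the projection. Theorem~\ref{thm.cplx} bounds the cost for every $\theta$.

If $\theta\ge\theta^*$, then $\cV$ contains a point $v$ with $\norm v_\infty\le1$. Hence
$\hat J(x)=\norm{\hat Ax}_1-\ip v{\hat Ax}\ge0=\hat J(0)$, and \eqref{normal} holds with $x^*=0$. By
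Theorem~\ref{thm.cvg}, the run stops in Step 4 with a point $\bar v\in\cV$ such that
$\norm{\bar v}_\infty\le1+\veps$. We accept a guess exactly when the run ends in this way. The
least-squares residual determines $\theta^*$ to within a factor $\sqrt m$. So $O(L)$ steps of bisection
on $\log\theta$ give a point of value at most $(1+\veps)^2\theta^*$, and it remains to replace $\veps$
by $\veps/3$.

As in the proof of Theorem~\ref{main}, the extra powers of $L$ are absorbed into $\cN$.
\end{proof}

Since $\{Ax+b\}$ ranges over all affine sets, the corollary also covers the constrained problems
$\min\{\norm z_1\mid Fz=d\}$ and $\min\{\norm z_\infty\mid Fz=d\}$ studied in \cite{EV}.

\section{Conclusion}

We have shown that exact penalty subproblems on product sets, and with them $\ell_1$ and $\ell_\infty$
regression, can be solved to fixed relative accuracy with $O(m^{1/3-c})$ diagonally weighted
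least-squares solves, where $c=1/20000$ is permissible. The saving comes from predicting which rows need
extra weight, using one random sketch for more predictions than it cost solves.

The result is asymptotic and assumes exact arithmetic, and we make no claim about practical
performance. Our bound is stated in terms of the number of rows. It does not improve on the cube root of
the rank, or of the number of blocks, when that quantity is much smaller than $m$. It also leaves the
$\sqrt m$ bound for linear programming at high accuracy unchanged. The true exponent for regression
remains open.

\end{document}
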